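\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Ho}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\KMW}{\mathbf K^{\mathrm{MW}}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Tel}{Tel}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\hgt}{ht}

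\title{Rational curves as configurations: motivic scanning and splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A rational curve in a flag variety is a configuration of poles on the line,
labelled by principal parts. Thickening these configurations by a contractible
space of extensions makes scanning equivariant for the algebraic loop group.
We deduce the motivic analogue of Segal's theorem on rational functions, which
was conjectured by Cazanave: over a perfect field of characteristic not two, the
stabilised scheme of pointed rational functions is motivically equivalent to the
degree zero part of $\Omega_{\PP^1}\PP^1$. The same holds, in every
characteristic, for all flag varieties of split simple groups of rank at least
two. An algebraic power set map then gives stable splittings of Snaith type for
the $\PP^1$-loop spaces of projective spaces.
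\end{abstract}

\section{Introduction}

Spaces of rational curves are finite dimensional models for double loop spaces.
Segal \cite{Seg79} showed that the space of pointed rational functions of degree
$d$ has the homotopy type of a component of $\Omega^2S^2$ in a range growing with
$d$. This was extended to Grassmannians by Kirwan \cite{Kir86} and to all flag
manifolds by Boyer, Hurtubise, Mann and Milgram \cite{BHMM}. For projective
spaces, Cohen, Cohen, Mann and Milgram \cite{CCMM} identified the approximations
stably with wedges of the summands in Snaith's splitting \cite{Sna74}.

Both sides of Segal's theorem make sense over a field, in the homotopy theory of
Morel and Voevodsky \cite{MV}, where $\Omega^2$ becomes the functor
$\Omega_{\PP^1}$ of pointed maps out of the projective line. Cazanave conjectured
in his thesis \cite{Caz09} that the approximation persists in this setting. He
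proved the corresponding statement for path components over a field
\cite{Caz12}: the monoid of naive homotopy classes of rational functions has
Morel's group $[\PP^1,\PP^1]$ as its group completion. Horel \cite{Hor} later
compared the stabilised scheme of rational functions with configuration spaces
in motivic cohomology, and classes of spaces of curves in flag varieties have
been computed in the Grothendieck ring \cite{BEMSV}. Beyond path components, the
comparison with the loop space has to our knowledge been made only on complex or
real points. Geometric models are known for simplicial loops on a suspension
\cite{AWW}, for $\Gm$-loops on a split reductive group \cite{Bac19}, and for
infinite $\PP^1$-loop spaces \cite{GP}. The Freudenthal theorem of Asok, Bachmann
and Hopkins \cite{ABH} describes single $\PP^1$-loop spaces of highly connected
spheres in a range, but it does not apply to $\Omega_{\PP^1}\PP^1$.

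\vskip .1in
{\it Contents and results:}

Let $k$ be a perfect field and $G/P$ a flag variety of a split simple group over
$k$. Let $\Rat_d$ be the scheme of pointed maps $\PP^1\to G/P$ of degree $d$, and
$\Omega^d(G/P)$ the degree $d$ part of the motivic loop space
$\Omega_{\PP^1}(G/P)$. We define stabilisation maps which raise the degree, and
write $\Rat_\infty$ for the colimit. For $\PP^1$ the $N$th of these maps is the
continued fraction step $(f,g)\mapsto(t^{2N}f+g,\,-f)$.

Our first goal is to show that the tautological maps $\Rat_d\to\Omega^d(G/P)$
assemble to a motivic equivalence
\[
 \sigma:\Rat_\infty\xrightarrow{\ \simeq\ }\Omega^d(G/P).
\]
For $\PP^1$ in characteristic not two this is Theorem \ref{thm:line}. It is the
form in which we prove Cazanave's conjecture for rational functions. For groups
of rank at least two it is Theorem \ref{thm:flag}, which holds in all
characteristics and says more: on smooth affine schemes polynomial homotopies
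already compute the loop space.

The method resembles that of Manthorpe and Tillmann \cite{MT}. They replace a
configuration in a manifold by its contractible space of tubular neighbourhoods.
Scanning then involves no choices, and so commutes with diffeomorphisms. We view
a rational curve as a configuration of poles labelled by principal parts, as in
\cite{Gra89,BHMM}, and in section 2 we replace it by the contractible space of
all extensions of its labels over the affine line. Scanning becomes restriction
from $\A^1$ to $\Gm$, and the group $G(k[t,t^{-1}])$ takes the place of the
diffeomorphism group. In section 3 we show that translating by elementary
elements of this group does not change the stabilised configuration space. This
produces a quasifibration over the loop group, much as in the group completion
theorem \cite{MS76}, and the equivalence follows.

Our second goal is a stable splitting. In \cite{MT} splittings come from a
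natural power set map, which records all subconfigurations. In section 4 we
record instead all subconfigurations of the base locus of a tuple of polynomials.
This is a motivic form of Vassiliev's resolution of a discriminant \cite{Vas92}.
For every $m\geq1$ (in characteristic not two if $m=1$) we obtain
\[
 \Sigma^\infty\,\Omega_{\PP^1}(\A^{m+1}\smallsetminus0)_+\ \simeq\ \bigoplus_{j\geq0}D_j
\]
in $\SH(k)$. Here $D_j$ is a finite cell spectrum with all its cells in weight
$mj$, and the summands with $j\leq d$ make up $\Rat_d$; see Theorem
\ref{thm:snaith}. On complex points splittings of this kind are due to
\cite{CCMM} and \cite{Caz09}.

\vskip .1in
{\it Future work and extensions:}

We do not prove the theorem for $\PP^1$ in characteristic two. Cazanave's
conjectures also concern configurations with labels in an arbitrary smooth
variety, and we do not treat these. For flag varieties other than projective
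spaces we identify the colimit but give no stable range.

\section{Thickened configuration spaces and twisted labels}

We describe rational curves as labelled configurations, thicken them without
changing their homotopy type, and construct the stabilisation maps.

\subsection{Conventions}

A \emph{functor} is a set valued functor on finitely generated algebras over $k$,
or over a given such algebra $A$. We extend it to local rings and fields by
filtered colimits. Let $\Sing F(A)$ be the simplicial set $F(A[\Delta^\bullet])$,
where $\Delta^\bullet$ is the algebraic simplex. A map of functors is a
\emph{naive equivalence} if it induces an objectwise weak equivalence on $\Sing$,
and $F$ is \emph{contractible} if $F\to *$ is a naive equivalence. The functor
$\Sing F$ is $\A^1$-invariant, and $\Sing$ turns polynomial homotopies into
simplicial ones.

Let $\Ho(A)$ be the homotopy category of simplicial functors on $A$-algebras for
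the objectwise weak equivalences. We regard $F$ as an object of $\Ho(A)$ through
$\Sing F$. A morphism in $\Ho(A[u])$ between two functors defined over $A$ is a
polynomial homotopy, so its restrictions to $u=0$ and $u=1$ agree in $\Ho(A)$.
Motivic spaces are determined by their values on smooth affine schemes
\cite{AHW1}. We write $L$ for motivic localisation; it inverts naive
equivalences.

Put $\tau=t^{-1}$. Let $\K=\K(A)$ be the localisation of $A[t]$ at the monic
polynomials. It contains the ring $\OO=A[\tau]_{1+\tau A[\tau]}$ of functions
regular at infinity, and the ideal $\mm=\tau\OO$ lies in the Jacobson radical of
$\OO$. For a monic polynomial $p$, division with remainder gives
\begin{equation}\label{eq:division}
 \K=pA[t]\oplus t^{\deg p}\mm .
\end{equation}
For a scheme $Y$ we write $Y[t]$, $Y[t^\pm]$ and $Y(\K)$ for the functors which
take $A$ to the points of $Y$ over $A[t]$, $A[t,t^{-1}]$ and $\K(A)$.

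Let $G$ be split, simple and simply connected, with maximal torus $T$ and root
subgroups $x_\alpha$. Let $E(A)\subset G(A)$ be generated by the root elements.
Let $P\neq G$ be a standard parabolic subgroup, and $H$ the unipotent radical of
the opposite parabolic. Let $P'\subset P$ be generated by the root subgroups of
$P$. Then $S=P/P'$ is a split torus, $T(k)\to S(k)$ is onto, and
\[
 X=G/P'
\]
is a right $S$-torsor over $G/P$ with base point $o$. The map $(h,s)\mapsto hos$
is an open immersion $H\times S\to X$. An element of $T$ acts on $o$ through its
image in $S$. Degrees of curves lie in the cocharacter lattice $\Lambda$ of $S$,
and we write $t^d\in S(k[t^\pm])$ for $d\in\Lambda$.

We use two homotopy invariance theorems. In both, $R$ is a smooth $k$-algebra.
\begin{itemize}
\item[(A)] Nisnevich locally trivial torsors over $R[u_1,\dots,u_q]$ under $G$ or
$P'$ are extended from $R$, and $\Sing Y(R)\to LY(R)$ is a weak equivalence for
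$Y=G$ and $Y=X$. See \cite[\S2.4, \S3.3]{AHW2}, and \cite{AHW3} for finite
fields; torsors under $P'$ on an affine scheme are classified by torsors under
its split semisimple Levi factor.
\item[(B)] If $G$ has rank at least two, every $g\in G(R[u_1,\dots,u_q])$ with
$g(0)=1$ lies in $E(R[u_1,\dots,u_q])$ \cite[Theorem 1.3]{Sta14}.
\end{itemize}
Applied to the pullback of $G\to X$, statement (A) shows that every
$x\in X(R[\Delta^q])$ has the form $gx_0$, where $g\in G(R[\Delta^q])$ and
$x_0\in X(R)$ is the value of $x$ at a vertex.

\subsection{The definition of thickened configuration spaces}

Let $H(\mm)$ and $S(1+\mm)$ be the groups of $\OO$-points that equal $1$ at
infinity. For $d\in\Lambda$ define subfunctors $U(d)\subset V(d)\subset X(\K)$ by
\[
 U(d)=H(\mm)\,o\,t^dS(1+\mm),\qquad V(d)=H(\K)\,o\,t^dS(1+\mm).
\]
An $\OO$-point of $X$ with value $o$ at infinity lies in the open set
$H\times S$. Hence
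\begin{equation}\label{eq:disc}
 U(d)=\{xt^d : x\in X(\OO),\ x(\infty)=o\}.
\end{equation}
A map $(\PP^1_A,\infty)\to(G/P,o)$ of degree $d$ pulls $X$ back to the torsor with
clutching function $t^d$, and the identification is unique once it is fixed at
infinity. Therefore
\[
 \Rat_d=X[t]\cap U(d).
\]
The \emph{thickened configuration space} of degree $d$ is $X[t]\cap V(d)$.

\begin{example}\label{ex:proj}
For $G/P=\PP^m$ we have $X=\A^{m+1}\smallsetminus0$. A point of $\Rat_d$ is a
unimodular tuple $(f_0,\dots,f_m)$ of polynomials, with $f_0$ monic of degree $d$
and the others of smaller degree. Equivalently, it is the configuration $f_0=0$
together with a label, which is a map from this finite scheme to
$\A^m\smallsetminus0$. In the thickened space the degrees of $f_1,\dots,f_m$ are
unrestricted. So it parametrises a labelled configuration together with an
extension of the label to a map $\A^1\to\A^m$.
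\end{example}

Let $\lambda$ be the sum of the positive coroots; we use the same letter for its
image in $\Lambda$. For $N\geq0$ put $a_N=t^{-N\lambda}\in T(k[t^\pm])$.
Conjugation by $a_N$ multiplies the coordinate of a negative root $\alpha$ by
$t^{2N|\hgt\alpha|}$. We set
\[
 H_N=a_NH(\mm)a_N^{-1},\qquad U(d,N)=H_N\,o\,t^dS(1+\mm)=a_NU(d+N\lambda).
\]
Then $U(d)\subset U(d,N)\subset V(d)$.

\subsection{Twisted labels and homotopy equivalences}

We shall twist the labels by replacing $X[t]$ with a translate $\gamma X[t]$. Let
$p\in A[t]$ be monic. A subfunctor $W\subset X(\K)$ on $A$-algebras has
\emph{level $p$} if it is stable under all $g\in G[t]$ with $g\equiv1$ modulo
$p$. These $g$ form a normal subgroup, so translation by $G(A[t])$ preserves the
level.

Every translate $\gamma X[t]$ with $\gamma\in G(\K(A))$ has a level. Indeed,
embed $G$ in some $\SL_n$ and choose a monic $q$ such that $q\gamma^{\pm1}$ are
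polynomial matrices. If $g\equiv1$ modulo $q^2$, then
$\gamma^{-1}g\gamma=1+\gamma^{-1}(g-1)\gamma$ lies in $G[t]$. When
$\gamma\in G(A[t^\pm])$ we may take $q$ to be a power of $t$.

\begin{lemma}\label{lem:thick}
Let $W$ have level $p$, let $2N\geq\deg p$, and let $v\in H(\K(A))$. Then the
inclusion
\[
 W\cap\big(H_Nv\,o\,t^dS(1+\mm)\big)\longrightarrow W\cap V(d)
\]
is a naive equivalence.
\end{lemma}

\begin{proof}
Products of root elements, ordered by the absolute value of the height, give
coordinates on $H$. Let $\Gamma$ be the kernel of reduction modulo $p$ on $H[t]$;
it consists of the elements with all coordinates divisible by $p$. Let
$F\subset H(\K)$ consist of the elements with all coordinates in
$t^{\deg p}\mm$. The height filtration of $H$ is a central series. Induction
along it, using \eqref{eq:division}, shows that multiplication
$\Gamma\times F\to H(\K)$ is bijective. Since $F$ lies in the subgroup $H_N$,
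this restricts to a bijection $(\Gamma\cap H_N)\times F\to H_N$.

Put $W_0=W\cap(Fv\,o\,t^dS(1+\mm))$. As $W$ is stable under $\Gamma$, the map in
the lemma is the inclusion $(\Gamma\cap H_N)\times W_0\to\Gamma\times W_0$. Both
groups are contracted by scaling the coordinates.
\end{proof}

With $W=X[t]$, $p=1$ and $N=0$, the lemma says that thickening does not change
the homotopy type of $\Rat_d$.

\subsection{Stabilisation}

The product of the elements $x_{-\alpha_i}(1)$ along a reduced word for the
longest element of the Weyl group lies in the open Bruhat cell. It moves $o$ to a
point $ho$ with $h\in H(k)$. So $ho\in wH(k)\,o\,S(k)$ for a representative
$w\in G(k)$ of the longest element. After changing $w$ by an element of $T(k)$ we
have
\[
 ho=wh'o\qquad\text{with }h,h'\in H(k).
\]
Put $u_N=a_Nha_N^{-1}$. This element lies in $H(k[t])$, is congruent to $1$ modulo
$t^{2N}$, and normalises $H_N$.

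\begin{lemma}\label{lem:step}
For $N\geq1$ we have $u_NU(d,N)\subset wU(d+2N\lambda)$.
\end{lemma}

\begin{proof}
Put $e=d+N\lambda$. By \eqref{eq:disc} we have $hU(e)=wh'U(e)$. The longest
element sends $\lambda$ to $-\lambda$, so $a_Nw=wa_N^{-1}$. Hence
\[
 u_NU(d,N)=a_NhU(e)=wa_N^{-1}h'U(e).
\]
Now use $a_N^{-1}H(\OO)a_N\subset H(\mm)$ and $a_N^{-1}o=o\,t^{N\lambda}$.
\end{proof}

Fix $d\in\Lambda$. Put $d_0=d$ and $d_{r+1}=d_r+2(r+1)\lambda$, and define
\[
 V_r=w^rV(d_r),\quad U_r=w^rU(d_r),\quad U_r^+=w^rU(d_r,r+1),\quad
 g_r=w^ru_{r+1}w^{-r}.
\]
Then $U_r\subset U_r^+\subset V_r$, and $g_rU_r^+\subset V_r\cap U_{r+1}$ by Lemma
\ref{lem:step}. With $c_r=g_{r-1}\cdots g_0\in E(k[t])$ we obtain an increasing
union
\[
 U_\infty=\bigcup_rc_r^{-1}U_r=\bigcup_rc_r^{-1}U_r^+,
\]
and we define $\Rat_\infty=X[t]\cap U_\infty$. This is the colimit of the schemes
$\Rat_{d_r}$ along the \emph{stabilisation maps} $x\mapsto w^{-1}u_{r+1}x$. For
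$\SL_2$, with $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$,
these are the continued fraction steps of the introduction.

\begin{remark}
For $\PP^1$ the choice of stabilisation matters. Our steps add hyperbolic forms to
the B\'ezout form of a rational function. Over $\mathbb R$, repeatedly adding one
function of degree one adds only definite forms, and by \cite{Caz12} the
resulting colimit misses components of the loop space.
\end{remark}

\section{The scanning map}

We define the scanning map and prove an equivariance statement for the twisted
configuration spaces. From it we deduce that scanning is an equivalence, first in
rank at least two and then for the projective line.

\subsection{Definition}

Write $\bar U=U\cap X[t^\pm]$ for a subfunctor $U\subset X(\K)$. For a smooth
$k$-algebra $R$ form the homotopy pullback
\[
 \Omega[U](R)=\Sing X[t](R)\times^h_{\Sing X[t^\pm](R)}\Sing\bar U(R).
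\]
The strict pullback maps to the homotopy pullback, which gives a map
$\Sing(X[t]\cap U)\to\Omega[U]$. It involves no choices, and it commutes with
inclusions of subfunctors and with translation by $G(k[t])$.

The torsor $X$ defines a degree map from $\Omega_{\PP^1}L(G/P)$ to
$\Omega_{\PP^1}BS=\Lambda$, and $\Omega^d(G/P)$ denotes its fibre over $d$. Thus
$\Omega^0(G/P)=\Omega_{\PP^1}LX$.

\begin{lemma}\label{lem:loops}
The functor $\bar U(d)$ is contractible, and $\Omega[U(d)]\simeq\Omega^d(G/P)$.
Under this equivalence the map from $\Rat_d$ is the tautological one.
\end{lemma}

\begin{proof}
By \eqref{eq:disc} and Zariski gluing, $\bar U(d)$ consists of the $xt^d$ with
$x\in X(A[\tau])$ and $x(0)=o$. The substitution $\tau\mapsto u\tau$ contracts it.
Since $BS$ is motivically local, the fibre of $L(G/P)\to BS$ is $LX$. Descent for
the standard cover of $\PP^1_R$ therefore expresses $\Omega^d(G/P)(R)$ as the
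homotopy pullback of
\[
 LX(R[t])\longrightarrow LX(R[t^\pm])\xleftarrow{\ \cdot t^d\ }LX(R[\tau])_o,
\]
where the last term is the contractible fibre of evaluation at $\tau=0$. By (A)
this is $\Omega[U(d)](R)$. A point of $\Rat_d$ is sent to the lifts of the
corresponding curve over the two charts, which proves the last claim.
\end{proof}

It follows that $\bar U_\infty$ is contractible, and that each inclusion
$c_r^{-1}U_r\subset U_\infty$ induces an equivalence on $\Omega[-]$. The
\emph{scanning map} is
\[
 \sigma:\Sing\Rat_\infty\longrightarrow\Omega[U_\infty]\simeq\Omega^d(G/P).
\]
Its restriction to $\Rat_{d_r}$ is the tautological map followed by an equivalence
$\Omega^{d_r}(G/P)\simeq\Omega^d(G/P)$, which is the identity for $r=0$.

We now let the loop group move the labels. Define
\[
 Y=\{(\gamma,x)\in G[t^\pm]\times X[t] : \gamma x\in U_\infty\}.
\]
The fibre of $Y\to G[t^\pm]$ over $\gamma$ is isomorphic to the twisted
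configuration space $\gamma X[t]\cap U_\infty$.

\begin{proposition}\label{prop:hofib}
For a smooth $k$-algebra $R$, the homotopy fibre of
$\Sing Y(R)\to\Sing G[t^\pm](R)$ over $1$ is $\Omega[U_\infty](R)$. The map to it
from the strict fibre is $\sigma$.
\end{proposition}

\begin{proof}
The action map $\mu:\Sing(G[t^\pm]\times X[t])(R)\to\Sing X[t^\pm](R)$ is
equivariant for the simplicial group $\Sing G[t^\pm](R)$. By (A) for the ring
$R[t^\pm]$, every simplex of the target is a translate of a totally degenerate
one. So $\mu$ is a product over each simplex, and pullbacks along $\mu$ are
homotopy pullbacks. In particular $\Sing Y(R)$ is the homotopy pullback of $\mu$
and $\Sing\bar U_\infty(R)$. Taking the homotopy fibre over $1$ replaces $\mu$ by
the inclusion of $\Sing X[t](R)$.
\end{proof}

\subsection{Equivariance}

Let $W\subset X(\K)$ be a subfunctor on $A$-algebras which has a level. For large
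$r$, Lemma \ref{lem:thick} applied to $w^{-r}W$ with $v=u_{r+1}$ shows that the
left hand inclusion in
\[
 W\cap V_r\longleftarrow W\cap g_rU_r^+\longrightarrow W\cap V_{r+1}
\]
is a naive equivalence. So the zigzag defines a morphism
$b_r:W\cap V_r\to W\cap V_{r+1}$ in $\Ho(A)$. Let $\Tel(W)$ be the homotopy
colimit of the $b_r$ for large $r$. Up to isomorphism it depends only on the
sequence in $\Ho(A)$.

The advantage of the thickened spaces is that they have many symmetries.

\begin{proposition}\label{prop:invariance}
For $\gamma\in E(\K(A))$ we have $\Tel(\gamma X[t])\cong\Tel(X[t])$ in $\Ho(A)$.
\end{proposition}

\begin{proof}
By induction on word length it suffices to compare a translate $W$ of $X[t]$ with
$x_\alpha(f)W$, where $f\in\K(A)$.

A negative root subgroup either lies in $H$, or lies in $P'$ and normalises $H$.
In both cases its $\K$-points preserve every $V(e)$. Conjugation by $w$
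interchanges positive and negative root subgroups. Hence $x_\alpha(\K)$ preserves
$V_r$ for all $r$ of one parity.

Consider the functor $W_u=x_\alpha(uf)W$ on $A[u]$-algebras. It is a translate of
$X[t]$, so it has a level. For $r$ of the given parity, $x_\alpha(uf)$ is an
isomorphism from $W\cap V_r$, which is defined over $A$, to $W_u\cap V_r$. Through
these isomorphisms the composite $b_{r+1}b_r$ for $W_u$ becomes a morphism
$W\cap V_r\to W\cap V_{r+2}$ in $\Ho(A[u])$. Its restrictions to $u=0$ and $u=1$
agree. They are the composites $b_{r+1}b_r$ for $W$ and for $x_\alpha(f)W$. So the
two sequences have isomorphic cofinal subsequences.
\end{proof}

\begin{theorem}\label{thm:equivariance}
If $\gamma\in G(A[t^\pm])\cap E(\K(A))$, then
$\gamma X[t]\cap U_\infty\cong\Rat_\infty$ in $\Ho(A)$.
\end{theorem}

\begin{proof}
The functor $\gamma X[t]\cap U_\infty$ is the colimit of the functors
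$c_r\gamma X[t]\cap U_r^+$ along the maps $g_r$. All the translates
$c_r\gamma X[t]$ have the same level $t^\ell$. Choose $r_0$ with $2r_0\geq\ell$
and put $W=c_{r_0}\gamma X[t]$. For $r\geq r_0$ we have $g_r\equiv1$ modulo
$t^\ell$, and hence $c_r\gamma X[t]=W$.

For these $r$ the inclusion $W\cap U_r^+\to W\cap V_r$ is a naive equivalence by
Lemma \ref{lem:thick}. Scaling the coordinates of $u_{r+1}$ gives a path from $1$
to $g_r$ which preserves both $W$ and $V_r$. So this inclusion is homotopic to the
composite
\[
 W\cap U_r^+\xrightarrow{\ g_r\ }W\cap g_rU_r^+\subset W\cap V_r .
\]
Thus $g_r:W\cap U_r^+\to W\cap U_{r+1}^+$ represents $b_r$, and
$\gamma X[t]\cap U_\infty\cong\Tel(W)$. For $\gamma=1$ this reads
$\Rat_\infty\cong\Tel(X[t])$. Since $c_{r_0}\gamma\in E(\K(A))$, Proposition
\ref{prop:invariance} completes the proof.
\end{proof}

\subsection{Homotopy equivalence in higher rank}

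We need a criterion for quasifibrations. For a map of functors $Y'\to Z$ and
$z\in Z(A)$, let $Y'_z$ denote the fibre, a functor on $A$-algebras.

\begin{lemma}\label{lem:quasi}
Let $z\in Z(R)$, and let $F$ be a functor on $k$-algebras. Suppose that
$Y'_y\cong F$ in $\Ho(R[\Delta^p])$ for every simplex $y\in Z(R[\Delta^p])$ in the
component of $z$. Then $\Sing Y'_z(R)$ maps by a weak equivalence to the homotopy
fibre of $\Sing Y'(R)\to\Sing Z(R)$ over $z$.
\end{lemma}

\begin{proof}
Consider the bisimplicial set
\[
 M_{p,q}=\coprod_{y\in Z(R[\Delta^p])}Y'_y(R[\Delta^p][\Delta^q]).
\]
For fixed $q$ it is $\Sing$ of the functor
$A\mapsto\coprod_{y\in Z(A)}Y'_y(A[\Delta^q])$, evaluated at $R$. A linear
contraction of $\Delta^q$ deforms this functor onto $Y'$. Hence
$\Sing Y'(R)=M_{\bullet,0}$ maps to the diagonal of $M$ by a weak equivalence over
$\Sing Z(R)$. The same holds for the strict fibres over $z$.

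For fixed $p$, the fibre of $M_{p,\bullet}$ over $y$ is
$\Sing Y'_y(R[\Delta^p])$. Over the component of $z$, simplicial operators induce
weak equivalences between these fibres, because $\Sing F$ is $\A^1$-invariant. By
the lemma underlying Quillen's Theorem B \cite[IV.5.7]{GJ}, the homotopy fibre of
the diagonal of $M$ over $z$ is its strict fibre.
\end{proof}

\begin{theorem}\label{thm:flag}
Let $G$ have rank at least two. For every smooth $k$-algebra $R$ the scanning map
\[
 \sigma:\Sing\Rat_\infty(R)\longrightarrow\Omega^d(G/P)(R)
\]
is a weak equivalence. In particular $\Rat_\infty\to\Omega^d(G/P)$ is a motivic
equivalence.
\end{theorem}

\begin{proof}
By (B) for the ring $R[t^\pm]$, every simplex in the identity component of
$\Sing G[t^\pm](R)$ lies in $E(R[\Delta^p][t^\pm])$. By Theorem
\ref{thm:equivariance}, Lemma \ref{lem:quasi} applies to $Y\to G[t^\pm]$ with
$F=\Rat_\infty$. Now use Proposition \ref{prop:hofib}.
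\end{proof}

\subsection{The projective line}

Let $G=\SL_2$, so that $X=\A^2\smallsetminus0$. Statement (B) now fails, and the
loop space is not connected. We first deloop the scanning map and then study its
effect on components.

Let $\Gr=G[t^\pm]/G[t]$, the quotient being taken objectwise. Let $\Gr'\subset\Gr$
consist of the classes with a representative in $G[t^\pm]\cap E(\K)$. We shall use
that a matrix in $\SL_2$ of any ring is elementary if one of its entries is a
unit.

\begin{lemma}\label{lem:deloop}
The scanning map is equivalent to $\Omega\Sing\Gr'\to\Omega\Sing\Gr$.
\end{lemma}

\begin{proof}
The group $G[t]$ acts freely on $Y$ by $(\gamma,x)g=(\gamma g,g^{-1}x)$. Let
$\bar Y\to\Gr$ be the quotient of $Y\to G[t^\pm]$. The two maps have the same
strict fibres and, after applying $\Sing$, the same homotopy fibres.

Over any ring, $\SL_2$ acts transitively on unimodular pairs, and the stabiliser
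of $o$ is $\mathbb G_a$. So $\bar Y$ is the quotient of
$\{\gamma\in G[t^\pm]:\gamma o\in U_\infty\}$ by a free action of
$\mathbb G_a[t]$. The quotient of the same functor by a free action of
$\mathbb G_a[t^\pm]$ is $\bar U_\infty$. Both groups are contractible, and so is
$\bar U_\infty$. Hence $\bar Y$ is contractible.

If $\gamma o\in U_\infty$, then for some $r$ the first column of $c_r\gamma$ lies
in $U_r$, and so it has an entry which is a unit of $\K$. Thus $\gamma\in E(\K)$,
and $\bar Y$ maps into $\Gr'$. By Theorem \ref{thm:equivariance} and Lemma
\ref{lem:quasi}, the homotopy fibre of $\Sing\bar Y\to\Sing\Gr'$ is
$\Sing\Rat_\infty$. By Proposition \ref{prop:hofib}, that of
$\Sing\bar Y\to\Sing\Gr$ is $\Omega[U_\infty]$, and the map between the two is
$\sigma$.
\end{proof}

By (A) we have
$\Sing\Gr(R)\simeq LG(R[t^\pm])/LG(R)\simeq\Omega_{\Gm}LG(R)$. So $\Sing\Gr$ is a
motivic space; this is the description of the affine Grassmannian in \cite{Bac19}.
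Put $\mathcal G=\Omega\Sing\Gr'$, a presheaf of grouplike monoids.

\begin{lemma}\label{lem:local}
The map $B\mathcal G\to\Sing\Gr$ is a motivic equivalence.
\end{lemma}

\begin{proof}
Let $A$ be a noetherian local $k$-algebra with residue field $\kappa$, and let
$\gamma\in G(A[t^\pm])$. The ring $\kappa[t^\pm]$ is Euclidean, so there is a
$g\in E(A[t^\pm])$ such that $g^{-1}\gamma$ reduces to $1$. The vector bundle on
$\PP^1_A$ with clutching function $g^{-1}\gamma$ is trivial on the closed fibre,
and hence trivial by cohomology and base change. So $\gamma=gzx$ with
$x\in G(A[t])$, $z\in G(A[\tau])$ and $z(0)=1$.

The upper left entry of $z(u\tau)$ is a unit of $\K(A[u])$. Therefore the class of
$\gamma$ lies in $\Gr'(A)$, and it is joined to the base point by a path in
$\Gr'$. It follows that $\Gr'\to\Gr$ is a Zariski local isomorphism, and that the
base point component $B\mathcal G$ of $\Sing\Gr'$ is Zariski locally all of
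$\Sing\Gr'$. Finally, $F\to\Sing F$ is a motivic equivalence for every $F$.
\end{proof}

Morel \cite[Chapters 6 and 7]{Mor12} identifies $\pi_1^{\A^1}(G)=\pi_1^{\A^1}(X)$
with the sheaf $\KMW_2$. Here $X$ is the join $\Gm*\Gm\simeq\Sigma\Gm\wedge\Gm$,
and the loop given by a pair of units $(a,b)$ is the symbol $[a][b]$. He also
identifies $\pi_1(\Omega_{\Gm}LG)$ with the contraction $(\KMW_2)_{-1}=\KMW_1$, in
such a way that $[t][b]$ corresponds to $[b]$. So scanning induces a homomorphism
of Nisnevich sheaves of groups
\[
 \varphi:\pi_0(L\mathcal G)\longrightarrow\KMW_1 .
\]

\begin{proposition}\label{prop:components}
If $k$ does not have characteristic two, $\varphi$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $A$ be a henselian local ring of a smooth $k$-scheme, with fraction field $F$.

\emph{Injectivity.} Every element of $\pi_0(L\mathcal G)(F)$ is represented by a
point of $\Rat_\infty(F)$ \cite[\S2, Corollary 3.22]{MV}. Two such points lie in a
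common $\Rat_{d_r}(F)$. If they have the same image under $\varphi$, the two
rational functions have the same class in $[\PP^1_F,\PP^1_F]$. By
\cite[\S3]{Caz12}, the monoid of naive homotopy classes of pointed rational
functions over $F$ is the fibre product over $F^\times/F^{\times2}$ of $F^\times$
and the monoid of stable isomorphism classes of symmetric forms, and its map to
$[\PP^1_F,\PP^1_F]$ is a group completion. This monoid is cancellative, so the two
functions are naively homotopic. Thus $\varphi$ is injective over $F$.

For a dense open subscheme $Z'$ of a smooth scheme $Z$, the quotient $Z/Z'$ is
$\A^1$-connected; see \cite[Lemma 6.1.4]{Mor05}, and \cite{HK} for the geometric
input over finite fields. Hence a section of a pointed motivic space which is
generically trivial is Nisnevich locally trivial. So
$\pi_0(L\mathcal G)(A)\to\pi_0(L\mathcal G)(F)$ is injective, as in \cite{Cho14},
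and $\varphi$ is injective over $A$.

\emph{Surjectivity.} The subfunctor $E\cdot o\subset X$ contains the union of the
two subfunctors on which one coordinate is a unit. This union is naively
equivalent to $\Gm*\Gm$, and its inclusion in $X$ is the standard motivic
equivalence. Also $E\to E\cdot o$ is a principal $\mathbb G_a$-bundle. So for
$b\in A^\times$ the symbol $[t][b]$ is represented by a loop in
$\Sing E(A[t^\pm])$. The image of this loop in $\Sing\Gr(A)$ lies in
$\Sing\Gr'(A)$. Therefore $[b]$ is in the image of $\varphi$.

It remains to see that these symbols generate $\KMW_1(A)$. By \cite{Mor04},
$\KMW_1(F)$ is the fibre product of $F^\times$ and the fundamental ideal $I(F)$
over $F^\times/F^{\times2}$, with $[b]=(b,\langle b\rangle-1)$. The group
$\KMW_1(A)$ consists of the unramified pairs $(a,\xi)$. For such a pair
$a\in A^\times$, and $\xi$ comes from a form over $A$ by purity for Witt groups
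\cite{OP}. This form is diagonalisable and of even rank. After subtracting symbols
of units we may therefore assume that $\xi=0$. Then $a$ is a square, and
$(a,0)=[a]$.
\end{proof}

\begin{theorem}\label{thm:line}
If $k$ does not have characteristic two, the scanning map
$\Rat_\infty\to\Omega^d(\PP^1)$ is a motivic equivalence.
\end{theorem}

\begin{proof}
The functor $L$ preserves finite products. So $L\mathcal G$ is a grouplike monoid,
and the map from $B\mathcal G$ to the Nisnevich classifying space $BL\mathcal G$
is a motivic equivalence. The sheaf $\pi_1(BL\mathcal G)$ is strongly
$\A^1$-invariant by Proposition \ref{prop:components}. The higher homotopy sheaves
are homotopy sheaves in positive degree of the motivic space $L\mathcal G$, so
they are strongly $\A^1$-invariant too \cite[Theorem 1.9]{Mor12}. A connected
sheaf of spaces with these properties is $\A^1$-local
\cite[Lemma 2.2.11]{AWW}.

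By Lemma \ref{lem:local}, the map $BL\mathcal G\to\Sing\Gr$ is then an equivalence
of sheaves. Taking loops gives $L\mathcal G\simeq\Omega\Sing\Gr$, and by Lemma
\ref{lem:deloop} this is the assertion.
\end{proof}

\section{Stable splittings}

In this section $G/P=\PP^m$ with $m\geq1$, and $n=m+1$. We construct a power set
map which is natural for polynomial matrices. We use it to split $\Rat_d$, and
then the loop space.

{\it Constructions and assumptions:}
We use the six operations on $\SH$ \cite{Ayo07,CD}. For a smooth morphism $q$, the
left adjoint $q_\sharp$ of $q^*$ commutes with base change, and it is $q_!$
composed with suspension by the relative tangent bundle. In particular
$q_!\one=S^{-2e,-e}$ for a projection $q$ with fibre $\A^e$. Equivalences in $\SH$
of a variety are detected at its points \cite[Proposition B.3]{BH}.

\subsection{The power set map}

Let $\Pol_d\cong\A^{nd}$ be the space of tuples $x=(f_0,\dots,f_m)$, with $f_0$
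monic of degree $d$ and the others of smaller degree. Write $q$ for its structure
map. The open subscheme $\iota:\Rat_d\to\Pol_d$ is the set where the base locus
$x=0$ is empty.

For $I=\{i_1<\dots<i_r\}\subset\{1,\dots,d\}$ let $C_I\cong\A^{i_r}$ be the space
of chains $h_1\mid\dots\mid h_r$ of monic polynomials of degrees $i_1,\dots,i_r$.
Let $Z_I$ be the scheme of pairs consisting of such a chain and an $x\in\Pol_d$
divisible by $h_r$. It parametrises chains of subconfigurations of the base locus.
Division by $h_r$ gives
\[
 Z_I\cong C_I\times\Pol_{d-i_r}.
\]
The projection $\pi_I:Z_I\to\Pol_d$ is finite, because the $h_a$ are factors of
$f_0$. Put $Z_\emptyset=\Pol_d$. Forgetting members of a chain makes
$I\mapsto\pi_{I*}\one$ a cube in $\SH(\Pol_d)$.

For $0\leq j\leq d$ let $K^j$ be the total fibre of the face
$I\subset\{1,\dots,j\}$, and put $\Phi_j(d)=q_\sharp K^j$. These spectra form a
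tower
\[
 \Phi_d(d)\to\Phi_{d-1}(d)\to\dots\to\Phi_0(d)=\one .
\]
As $\iota^*K^j=\one$, adjunction gives compatible maps $\iota_\sharp\one\to K^j$.
Applying $q_\sharp$ yields the \emph{power set maps}
\[
 \rho_j:\Sigma^\infty(\Rat_d)_+\longrightarrow\Phi_j(d).
\]

\begin{lemma}\label{lem:resolve}
The map $\rho_d$ is an equivalence.
\end{lemma}

\begin{proof}
We show that $K^d$ vanishes at each point $x$ outside $\Rat_d$. Over the residue
field of $x$, the coordinates of $x$ generate the ideal of a monic polynomial $h$
of some degree $e$ with $1\leq e\leq d$. This remains true after any base change.
For $e\notin I$ the map $Z_{I\cup\{e\}}\to Z_I$ is therefore an isomorphism on
fibres over $x$. Indeed, both fibres are empty if $I$ has an element larger than
$e$, and otherwise a chain extends uniquely by $h$. By proper base change, the
cube pulled back to $x$ consists of equivalences in one direction, so its total
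fibre vanishes.
\end{proof}

Call an embedding $\beta:\Pol_d\to\Pol_{d'}$ \emph{admissible} if it has the form
$x\mapsto gx$ with $g\in\GL_n(k[t])$. The stabilisation maps extend to admissible
embeddings by Lemma \ref{lem:step}, since $\Pol_d$ is the set of polynomial
vectors in $U(d)$. For all $d<d'$ an example is
\[
 (f_0,f_1,f_2,\dots)\longmapsto(t^{d'-d}f_0+f_1,\,f_0,\,f_2,\dots).
\]
The tuples $x$ and $gx$ have the same base locus. So $\beta$ pulls back each $Z_I$
to $Z_I$, and $\beta^*K^j=K^j$ for $j\leq d$. We obtain maps of towers
$\Phi_j(d)\to\Phi_j(d')$ which commute with the power set maps.

\begin{lemma}\label{lem:natural}
An admissible embedding induces an equivalence $\Phi_j(d)\to\Phi_j(d')$ for all
$j\leq d$.
\end{lemma}

\begin{proof}
Choose an affine linear surjection $c$ from $\Pol_{d'}$ onto an affine space $Q$,
with fibre $\beta(\Pol_d)$ over $0$. By base change, the map in the lemma is the
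natural map from the fibre of $c_\sharp K^j\in\SH(Q)$ at $0$ to its image under
$(Q\to\operatorname{Spec}k)_\sharp$. That natural map is an equivalence for every
object of $\SH(Q)$ pulled back from $k$. So it suffices to show that
$c_\sharp\pi_{I*}\one$ is pulled back from $k$ for each $I\subset\{1,\dots,j\}$.

Since $\pi_I$ is proper, this object is a suspension of $(c\pi_I)_!\one$. We claim
that $c\pi_I$ is a projection with affine space as fibre. This is clear for
$I=\emptyset$. Otherwise, let $h$ be monic of degree $i_r\leq d$ over a field $F$.
Tuples of polynomials of degree less than $d$ surject onto $(F[t]/h)^n$, and so do
their images under $g$. These images form the kernel of the linear part of $c$.
Hence the multiples of $h$ in $\Pol_{d'}$ surject onto $Q$. Thus
$Z_I\to C_I\times Q$ is a surjective map of affine bundles over $C_I$. It is
therefore an affine bundle over an affine space, and trivial by the
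Quillen--Suslin theorem.
\end{proof}

\subsection{Stable splittings of spaces of rational curves}

Put $D_0=\one$. For $j\geq1$ let $D_j$ be the fibre of
$\Phi_j(j)\to\Phi_{j-1}(j)$.

\begin{theorem}\label{thm:split}
For $j\geq1$ the spectrum $D_j$ is built from $\binom{j-1}{r-1}$ cells
$S^{2mj-r,\,mj}$ for each $1\leq r\leq j$. There are equivalences
\[
 \Sigma^\infty(\Rat_d)_+\simeq\bigoplus_{j=0}^dD_j .
\]
Every admissible embedding induces a stably split injection
$\Rat_d\to\Rat_{d'}$, with cofibre $\bigoplus_{d<j\leq d'}D_j$.
\end{theorem}

\begin{proof}
The spectrum $D_j$ has a finite filtration with one quotient
$\Sigma^{-|I|}q_\sharp\pi_{I*}\one$ for each $I\subset\{1,\dots,j\}$ containing
$j$. For such $I$, the scheme $Z_I$ is an affine space of dimension $j$, while
$\Pol_j$ has dimension $nj$. Hence $q_\sharp\pi_{I*}\one=S^{2mj,mj}$. This gives
the cells.

By Lemmas \ref{lem:resolve} and \ref{lem:natural}, for any admissible embedding
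$\Pol_j\to\Pol_d$ the composite
\[
 \Sigma^\infty(\Rat_j)_+\longrightarrow\Sigma^\infty(\Rat_d)_+
 \xrightarrow{\ \rho_j\ }\Phi_j(d)
\]
is an equivalence. So the first map is split injective, with cofibre the fibre of
$\rho_j$. Also $\rho_j$ has a section, and hence so does every map in the tower
$\Phi_\bullet(d)$. By Lemma \ref{lem:natural} the layers of this tower are the
$D_j$, and by Lemma \ref{lem:resolve} its top is $\Sigma^\infty(\Rat_d)_+$.
\end{proof}

\subsection{Induced splittings for loop spaces}

Combining the splitting with the scanning theorems gives our last result.

\begin{theorem}\label{thm:snaith}
Let $m\geq1$, and if $m=1$ assume that $k$ does not have characteristic two. For
every $d\geq0$ there is an equivalence
\[
 \Sigma^\infty\,\Omega^d(\PP^m)_+\simeq\bigoplus_{j\geq0}D_j
\]
under which the tautological map from $\Rat_d$ is the inclusion of the summands
with $j\leq d$. In particular this map is split surjective in motivic cohomology,
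and an isomorphism in all weights less than $m(d+1)$.
\end{theorem}

\begin{proof}
By Theorems \ref{thm:flag} and \ref{thm:line}, the left hand side is the colimit
of the spectra $\Sigma^\infty(\Rat_{d_r})_+$, with $d_0=d$. By Theorem
\ref{thm:split}, each map in this sequence is split injective and adds the
summands $D_j$ with $d_r<j\leq d_{r+1}$. A cell of weight $mj$ has no motivic
cohomology in weights less than $mj$.
\end{proof}

For $d=0$ the left hand side is
$\Sigma^\infty\Omega_{\PP^1}(\A^{m+1}\smallsetminus0)_+$, and we obtain the
splitting stated in the introduction.

\begin{example}
For $m=1$ this splits $\Omega_{\PP^1}\SL_2$. The summand $D_1$ is
$\Sigma^\infty\Gm$, and $D_2$ has two cells, $S^{2,2}$ and $S^{3,2}$. On complex
points these are the circle and the two cells of the mod $2$ Moore spectrum with
which Snaith's splitting of $\Omega^2S^3$ begins.
\end{example}

\end{document}
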